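\documentclass[11pt]{amsart}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage{amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\vU}{\varUpsilon}
\newcommand{\vG}{\varGamma}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\YY}{\mathbb{Y}}
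\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\exend}{\hfill $\Diamond$}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Diffraction determines the tiling]{Diffraction determines the
  tiling:\\[2mm] Spectral rigidity of non-Pisot inflations\\[2mm]
  on three or more letters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We consider primitive inflation tilings of the line with at least
  three prototiles, subject to two algebraic non-degeneracy
  conditions. We show that, whenever the singular continuous parts of
  two of their diffraction measures fail to be mutually singular, the
  two hulls are mutually locally derivable, possibly after a
  reflection. For non-Pisot multipliers, spectral isomorphism,
  measure-theoretic isomorphism and mutual local derivability thus
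  coincide up to reflection. This is a theorem of Halmos--von Neumann
  type for a class of weakly mixing flows. The conditions hold, for
  instance, for all primitive invertible substitutions on three letters
  with irreducible characteristic polynomial.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Most work on the diffraction of inflation tilings concerns the spectral
type; see \cite{Q,TAO} for background. When the multiplier is not a
Pisot--Vijayaraghavan (PV) number, the only Bragg peak sits at the
origin \cite{Sol}. Baake, Frank, Grimm and Robinson \cite{BFGR} showed
for the rule $0\mapsto 0111$, $1\mapsto 0$ that the remaining
diffraction is singular continuous. Their method has since grown into a
general criterion in terms of the cocycle of Fourier matrices
\cite{BGM,BS,BS2}. Once the type is known, one faces the inverse
problem, which asks what such a measure reveals about the tiling.

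For the other spectral types, much information is lost. Distinct finite
sets can have the same diffraction \cite{RS}, and so can distinct model
sets \cite{GB}; see \cite{LM} for the general pure point case. The
Rudin--Shapiro chain diffracts like a sequence of coin tosses
\cite{TAO}. On the dynamical side, the theorem of Halmos and von
Neumann \cite{HvN} recovers an ergodic system with pure point spectrum
from its eigenvalues, but has no general counterpart for continuous
spectra. For singular continuous measures, Kamae \cite{Kam} separated
the spectra of digit sums in different bases, and Hochman \cite{Hoch}
showed how a measure that is invariant under multiplication by an
integer encodes this integer. Such results recover a scaling factor.
Rigidity theorems that recover the structure itself start from much
stronger input, such as a measurable factor map \cite{HP} or a
homeomorphism of the hulls \cite{BSw}.

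Below, we solve the inverse problem for a large class of non-PV
inflation rules on $d\geqslant 3$ letters, which we call
\emph{non-degenerate}. We require that the eigenvalues of the
substitution matrix satisfy no multiplicative relation except through
their product, and that the $2\!\times\!2$-minors of the Fourier
matrices have no common factor. Theorem~\ref{thm:main} then gives a
dichotomy for any two such rules. Either their singular continuous
spectra are mutually singular, or their hulls are mutually locally
derivable (MLD) up to a reflection. The conclusion cannot be improved,
because neither a mutual local derivation nor a reflection changes the
spectrum. We are not aware of an earlier result that recovers a weakly
mixing tiling system from its spectrum.

The proof first magnifies two overlapping spectra, in the spirit of
tangent measures \cite{Mat,Hoch}, and obtains an exact linear identity
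between the pair correlation measures. These measures only see the
Kronecker product of the Fourier matrix with its conjugate. We undo the
product by an argument of Goursat--Kolchin--Ribet type, compare
\cite[Sec.~1.8]{Katz}, which draws its strength from the geometry of the
cocycle near the origin. Finally, we show that an equivalence of the
cocycles maps tilings to tilings. \smallskip

The paper is organised as follows. Section~\ref{sec:prelim} fixes the
setting and defines non-degeneracy. Section~\ref{sec:overlap} derives
the exact identity, and Section~\ref{sec:algebra} determines the
invariant subspaces of the cocycle and of its tensor powers. The tiling
is reconstructed from the cocycle in Section~\ref{sec:recon}, and the
pieces are assembled in Section~\ref{sec:kron}. Section~\ref{sec:appl}
contains an example, a consequence for PV multipliers, and the cases
that remain open. Two general lemmas, on convolution equations and on
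the choice of scales, are proved in Appendices A and B.

\section{Setting and preliminaries}\label{sec:prelim}

\subsection{Substitution, inflation and hull}
Throughout, $\varrho$ is a primitive substitution on $d\geqslant 3$
letters whose substitution matrix $M$ has an irreducible characteristic
polynomial. Its roots are $\theta_1=\lambda,\theta_2,\dots,\theta_d$,
where $\lambda$ is the Perron--Frobenius (PF) eigenvalue. Since
$\lambda$ strictly dominates its conjugates, each power $\lambda^n$ with
$n\in\NN$ has degree $d$. We fix a positive left PF eigenvector
$(\ell_a)$ and regard $\varrho$ as an inflation rule for intervals of
these lengths. The overall scale is part of the data. The $\ell_a$ form
a $\QQ$-basis of a space $L\subset\RR$ that is one-dimensional over
$\QQ(\lambda)$. By a \emph{lattice}, we mean a finitely generated group
$\vG\subset L$ that contains all $\ell_a$ and satisfies
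$\lambda\vG\subseteq\vG$. Every finite subset of $L$ lies in a lattice.

The geometric hull $\YY$ is aperiodic and strictly ergodic under
translations, and does not change when $\varrho$ is replaced by a
power. In particular, a feature that is locally derived from a tiling
and occurs once will occur in every tiling of $\YY$, with bounded gaps
and with a positive frequency that does not depend on the tiling. By
recognisability \cite{Mos}, a tiling is MLD with each of its supertile
tilings. We refer to \cite[Chs.~4 and 5]{TAO} for these notions. A
second rule $\varrho'$ will have all its data marked by a prime.

\subsection{Chains and cycles}
Let $R=\CC[L]$ be the convolution ring of finite Dirac combs on $L$. It
is an integral domain, with field of fractions $K$. The dilation
$\delta_z\mapsto\delta_{\lambda z}$ defines an automorphism $\alpha$ of
$R$ and $K$, and also acts on infinite combs. A tilde denotes the
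involution $c\,\delta_z\mapsto\bar{c}\,\delta_{-z}$.

A \emph{chain} is a vector $\xi=(\xi_a)$ of measures with locally finite
support in $L$. We view $\xi_a(\{z\})$ as the weight of the tile
$[z,z+\ell_a)$ of type $a$. The finite chains form $R^d$, with basis
$(e_a)$. An element of $\YY$ with vertices in $L$ is a chain $\omega$
with weights $0$ and $1$, and this is what we mean by a \emph{tiling}
from now on. If $T_{ab}$ is the set of positions of the tiles of type $a$
in the supertile of type $b$, we put
\[
  B=\Bigl(\sum_{t\in T_{ab}}\delta_t\Bigr)_{a,b},\qquad
  \varrho\,\xi = B*\alpha\xi,\qquad
  \partial\xi=\sum_a q_a*\xi_a \quad\text{with}\quad
  q_a=\delta_{\ell_a}-\delta_0 .
\]
The Fourier transform of $B$ is, up to complex conjugation, the Fourier
matrix of \cite{BFGR}. The matrix of $\varrho^n$ is
$B^{(n)}=B\cdot\alpha B\cdots\alpha^{n-1}B$. Its determinant has total
mass $\det(M)^n\ne 0$.

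A telescoping sum gives $\partial\varrho=\alpha\partial$. This is the
fundamental formula of the Fox calculus \cite{Fox}, whose role for the
cocycle was noted in \cite{RSa,Sol25}. A chain with $\partial\xi=0$ is
called a \emph{cycle}. Every tiling is one. The space
\[
   V=\{\xi\in K^d : \partial\xi=0\}
\]
has dimension $d-1$, and $\varrho$ acts on it as an $\alpha$-semilinear
bijection. Applying the tilde to $B$ and $\partial$ gives the reflected
rule $\wt{\varrho}$, with hull $-\YY$ and space $\wt{V}$. It differs from
the rule with reversed words only by the choice of reference points.

\begin{fact}\label{fact:koszul}
  A $K$-linear form on $V$ that maps all vectors $q_ae_b-q_be_a$ into
  $R$ extends to an $R$-linear form on $R^d$. An $R$-linear form on
  $R^d$ that vanishes on $V\cap R^d$ is an $R$-multiple of $\partial$, and
  thus annihilates all cycles, including the infinite ones.
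\end{fact}

\begin{proof}
  The ring $R$ is free over the ring of Laurent polynomials in the
  $\delta_{\ell_a}$, so the $q_a$ form a regular sequence of length $d$.
  Their Koszul cohomology thus vanishes in degrees below $d$; see
  \cite[Ch.~17]{Eis}. The two claims express this vanishing in degrees
  $2$ and $1$, respectively.
\end{proof}

\subsection{Pair correlation measures and diffraction}
The pair correlation measures
\begin{equation}\label{eq:ups}
   \vU_{ab}=\frac{\wt{\omega_a}\circledast\omega_b}{\dens(\omega)} ,
\end{equation}
where $\circledast$ is the volume-averaged convolution and
$\dens(\omega)$ the density of vertices, do not depend on the tiling.
They have locally finite support in $L$. The weighted Dirac comb
$\sum_a u_a\omega_a$ has the diffraction measure
$\dens(\omega)\sum_{a,b}\overline{u_a}\,u_b\,\wh{\vU}_{ab}$. The vector
$\vU=(\vU_{ab})$ is annihilated by $\wt{\partial}$ in the first index and
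by $\partial$ in the second. It satisfies the renormalisation relation
\cite{BFGR,BGM}
\begin{equation}\label{eq:reno}
    (\wt{\varrho}\otimes\varrho)\,\vU \, := \,
    (\wt{B}\otimes B)*\alpha\vU \, = \, \lambda\,\vU .
\end{equation}

\begin{fact}\label{fact:type}
  The continuous part of the maximal spectral type of $(\YY,\RR)$ is the
  class of the continuous part of $\sum_a\wh{\vU}_{aa}$. If $\lambda$ is
  not a PV number, its singular continuous part is non-zero.
\end{fact}

\begin{proof}
  The functions obtained by smoothing the combs of level-$n$ supertiles,
  for $n\geqslant 0$, span a dense subspace of $L^2(\YY)$. Their spectral
  measures are the corresponding diffraction measures, multiplied by a
  density; compare \cite{BLvE}. By Cramer's rule, the convolution of such
  a comb with $\det B^{(n)}$ is an $R$-linear combination of the
  $\omega_a$. The Fourier transform of $\det B^{(n)}$ has only isolated
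  zeros, which gives the first claim. For non-PV $\lambda$, the flow is
  weakly mixing but not mixing \cite[Sec.~4]{Sol}. The second claim thus
  follows from the Riemann--Lebesgue lemma.
\end{proof}

We shall compare pair correlations modulo finite combs. Let
$\mathcal{L}$ be the $R$-module of measures with locally finite support
in $L$, and consider the $K$-vector space
$\cD=K\otimes_R(\mathcal{L}/R)$, on which $\alpha$ acts bijectively. A
measure $\Theta$ vanishes in $\cD$ if and only if $P*\Theta$ has finite
support for some $0\ne P\in R$. Two rules with the same $\lambda$ and $L$
are called \emph{linked} if the subspaces of $\cD$ spanned by the
$\vU_{ab}$ and by the $\vU'_{ab}$ have a non-zero intersection.

\subsection{Non-degenerate rules}
We call $\varrho$ \emph{non-degenerate} if it has the following two
properties.
\begin{enumerate}\itemsep=2pt
\item[(N1)] If $\theta_1^{m_1}\cdots\theta_d^{m_d}=1$ with $m_i\in\ZZ$,
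  then $m_1=\dots=m_d$.
\item[(N2)] For each $n\in\NN$, the $2\!\times\!2$-minors of $B^{(n)}$,
  viewed as Laurent polynomials in the $d$ variables $\delta_{\ell_a}$,
  have no common factor.
\end{enumerate}
Both properties pass to powers and to the reflected rule.

For a lattice $\vG$, the ring $\CC[\vG]$ is the coordinate ring of the
complex torus $X=\mathrm{Hom}(\vG,\CC^{\times})$. Here, $\alpha$ induces
an unramified finite self-map of $X$, again called $\alpha$. For a prime
divisor $D$ of $X$, one thus has $\ord_D(\alpha f)=\ord_{\alpha D}(f)$.
Condition (N2) says that no $B^{(n)}$ has rank at most $1$ along a
divisor, and this does not depend on the lattice.

\begin{lemma}\label{lem:divisor}
  For each prime divisor $D$ of $X$, the divisors $\alpha^nD$ with
  $n\geqslant 0$ are distinct.
\end{lemma}

\begin{proof}
  Otherwise, some prime divisor $\{p=0\}$ is fixed by some $\alpha^n$,
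  and $p$ divides $\alpha^np$. The Newton polytope of $p$ is then a
  Minkowski summand of its own image under multiplication by
  $\lambda^n$. This multiplication thus permutes the finitely many edge
  directions, which are $\QQ$-lines in $L$. Some power of $\lambda$ is
  then rational, a contradiction.
\end{proof}

\begin{fact}\label{fact:criteria}
  Condition \textnormal{(N1)} holds if $d$ is a prime, or if the Galois
  group of the characteristic polynomial is doubly transitive. Condition
  \textnormal{(N2)} holds if $\det B$ has at most $d-2$ irreducible
  factors over $\CC$, counted with multiplicity. In particular, it holds
  if $\varrho$ is invertible as an endomorphism of the free group.
\end{fact}

\begin{proof}
  The multiplicative relations span a Galois-invariant subspace of
  $\QQ^d$. Under either assumption, the hyperplane $\sum_i m_i=0$ is an
  irreducible module over $\QQ$. It is not contained in this subspace,
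  because $\lambda>|\theta_2|$. This gives (N1).

  If $B^{(n)}$ has rank at most $1$ along $D$, then
  $\sum_{j<n}\ord_{\alpha^jD}(\det B)\geqslant d-1$. By
  Lemma~\ref{lem:divisor}, $\det B$ then has at least $d-1$ factors. For
  invertible $\varrho$, the chain rule \cite{Fox} shows that $\det B$ is
  a unit.
\end{proof}

\section{Renormalisation analysis of a spectral overlap}
\label{sec:overlap}

The aim of this section is to show that two rules with overlapping
singular continuous spectra are linked. Non-degeneracy is not needed for
this.

\subsection{Two general tools}
The first tool says that combs with locally finite support satisfy no
more relations over compactly supported distributions than over finite
combs. We need a version that is stable under perturbations.

\begin{lemma}\label{lem:indep}
  Let $G$ be a free Abelian group of finite rank, and let
  $\pi_j\colon G\to\RR$ be homomorphisms that converge to some
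  $\pi\ne 0$. Assume that each $g\ne 0$ satisfies $\pi_j(g)\ne 0$ for all
  large $j$. Let $\Xi_1,\dots,\Xi_q$ be functions on $G$ that are linearly
  independent over $\CC[G]$, and assume that, for each $T>0$, only
  finitely many $g$ in their supports satisfy
  $\inf_j|\pi_j(g)|\leqslant T$.

  Then, given $C>0$, the following holds for all large $j$. If $\chi$ is
  a unitary character of $G$ and the $\psi_i$ are distributions with
  support in $[-C,C]$ such that
  \[
     \sum_{i=1}^{q}\psi_i*\sum_{g\in G}\Xi_i(g)\,\chi(g)\,
     \delta_{\pi_j(g)}=0,
  \]
  then all $\psi_i$ vanish.
\end{lemma}

We also apply this to constant sequences, with $\pi_j=\pi$ injective. The
second tool selects the scales at which we magnify. Let
$w(y)=(1+y^2)^{-3}$.

\begin{lemma}\label{lem:scales}
  Let $\sigma,\sigma'$ be translation bounded, positive measures on
  $\RR$, and let $A$ be a Borel set such that $\sigma|_A$ is continuous
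  and not singular to $\sigma'$. Then, there are $h>0$, $c_j\in\RR$, radii
  $r_j\to 0$ and constants $m_{j,0},m_{j,1}>0$ with the following
  properties. For a measure $\mu$ and $i\in\{0,1\}$, let $\mu_{j,i}$ be the
  image of $\mu$ under $k\mapsto y=(k-c_j)/r_j$, multiplied by
  $y^{2i}/m_{j,i}$. With $\eta=|\sigma'-h\sigma|+\sigma|_{\RR\setminus A}$,
  one has
  \begin{enumerate}\itemsep=2pt
  \item $\sup_j\int w\dd\sigma_{j,i}<\infty$ and
    $\int w\dd\eta_{j,i}\to 0$, for $i\in\{0,1\}$;
  \item $\sigma_{j,0}(\{|y|\leqslant\frac12\})\geqslant 1$ and
    $\sigma_{j,1}(\{1\leqslant|y|\leqslant 2\})\geqslant 1$.
  \end{enumerate}
\end{lemma}

The proofs are given in Appendices A and B. The factor $y^2$ is there
because a continuous measure may look like a single atom at most scales.

\subsection{Decorated tilings}
Fix a lattice $\vG$. For a unitary character $\chi$ of $\vG$ and a measure
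$\Xi$ on $\vG$, write $\Xi^{\chi}=\chi\,\Xi$. This operation respects
convolution. The \emph{type} of a vertex is the word $u=aa'$ formed by
the two adjacent tiles. For a tiling with a vertex at $0$, let $\omega_u$
be the comb of the vertices of type $u$, and define $\vU_{uv}$ as in
Eq.~\eqref{eq:ups}. Each $\vU_{ab}$ is a sum of some of the $\vU_{uv}$.

A family $\phi=(\phi_u)$ of compactly supported distributions defines a
\emph{decoration} $F$, with autocorrelation $\gamma_\phi$ and diffraction
$\tau_\phi$, via
\begin{equation}\label{eq:deco}
   F=\sum_u\phi_u*\omega_u^{\chi},\qquad
   \gamma_\phi=\sum_{u,v}\wt{\phi_u}*\phi_v*\vU^{\chi}_{uv},\qquad
   \tau_\phi=\wh{\gamma_\phi}.
\end{equation}
If $g$ has compact support and all $\phi_u*g$ are continuous, one has
\begin{equation}\label{eq:mean}
   \int|\wh{g}|^2\dd\tau_\phi=\frac{\MM\bigl(|F*g|^2\bigr)}{\dens(\omega)},
\end{equation}
where $\MM$ denotes the mean over $\RR$. Applied to $F=\omega_u^{\chi}$ and
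to the modulations of one test function with small support, this shows
that the Fourier transforms of the $\vU_{uv}^{\chi}$ are translation
bounded, uniformly in $\chi$. Since $\vU_{uv}$ has locally finite support,
they depend vaguely continuously on $\chi$.

We call a decoration \emph{simple} if it has the form
$\sum_a\phi^{\circ}_a*\omega_a^{\chi}$, where $\phi^{\circ}_a$ is a measure,
or the derivative of a measure, with support in $[0,\ell_a]$.

\begin{lemma}\label{lem:compact}
  There is a constant $C$ such that every simple decoration has a
  representation \eqref{eq:deco} in which each $\phi_u$ is supported in
  $[-C,C]$ and has Sobolev norm
  $\|\phi_u\|^2_{H^{-3}}\leqslant C\int w\dd\tau_\phi$.
\end{lemma}

\begin{proof}
  If $z$ is a vertex of type $u=aa'$, one has $F=\chi(z)\,\delta_z*\Phi_u$
  on $(z-\ell_a,z+\ell_{a'})$, where $\Phi_u$ depends only on $u$. Choose
  smooth functions $\beta_u$, supported in
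  $[-\frac23\ell_a,\frac23\ell_{a'}]$, whose translates to the vertices of
  any tiling sum to $1$. Then, $\phi_u=\beta_u\Phi_u$ represents $F$.

  Let $g_1$ vanish outside $[0,\frac1{10}\min_a\ell_a]$, be smooth away
  from $0$, and equal $t^2/2$ for small $t>0$. Then,
  $g_1'''=\delta_0+g_2$ with $g_2$ smooth, and both $|\wh{g}_i|^2$ are
  $O(w)$. Each vertex type has positive frequency. So,
  Eq.~\eqref{eq:mean} bounds the squared $L^2$-norms of $\Phi_u*g_1$ and
  $\Phi_u*g_2$ on $(-\frac34\ell_a,\frac34\ell_{a'})$ by a multiple of
  $\int w\dd\tau_\phi$. The claim follows from
  $\Phi_u=(\Phi_u*g_1)'''-\Phi_u*g_2$.
\end{proof}

\begin{lemma}\label{lem:atoms}
  Consider two decorations with the same character $\chi$. If both
  diffraction measures are supported in the zero set of $\wh{P}$, for a
  finite comb $P\ne 0$, their supports together contain at most one
  point.
\end{lemma}

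\begin{proof}
  Let $y$ be an atom of the diffraction of one of them, $F$ say. Dividing
  $\wh{P}$ by its zero at $y$ and smoothing, we find by the Paley--Wiener
  theorem a test function $g$ such that $F*g$ has diffraction
  $c\,\delta_y$ with $c>0$. The modulus of $(F*g)'-2\pi\ii y\,(F*g)$ is
  continuous, locally derived from the tiling, and of mean square $0$. It
  thus vanishes, and $F*g$ is a non-zero multiple of $\ee^{2\pi\ii yt}$.

  The value of $\overline{\chi(z)}\,(F*g)(z)$ at a vertex $z$ depends only
  on a patch of some fixed radius around $z$. So,
  $\chi(z)=\ee^{2\pi\ii yz}$ whenever $z$ is the distance between two
  occurrences of a sufficiently large patch. If $z>0$ is such a distance,
  then so is $\lambda z$. For two atoms $y$ and $y'$, both $(y-y')z$ and
  $(y-y')\lambda z$ are thus integers. Since $\lambda$ is irrational, we
  get $y=y'$.
\end{proof}

Next, choose $\Xi_1,\dots,\Xi_r$ among the $\vU_{ab}$ such that
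$\Xi_0=\delta_0,\Xi_1,\dots,\Xi_r$ are linearly independent over
$\CC[\vG]$, with $r$ maximal. Extend this to a maximal independent family
by $\Xi_{r+1},\dots,\Xi_q$ from the $\vU_{uv}$. There is a
$0\ne P\in\CC[\vG]$ such that each $P*\vU_{uv}$ is a combination of
$\Xi_0,\dots,\Xi_q$, and each $P*\vU_{ab}$ is one of $\Xi_0,\dots,\Xi_r$.
Consequently,
\begin{equation}\label{eq:expand}
    P^{\chi}*\gamma_\phi=\sum_{i=0}^{q}\psi_i*\Xi_i^{\chi},
\end{equation}
where $\psi_i=\sum_{u,v}Q_{iuv}^{\chi}*\wt{\phi_u}*\phi_v$ with fixed
$Q_{iuv}\in\CC[\vG]$. The coefficients in such an expansion are unique by
Lemma~\ref{lem:indep}. For a simple decoration, we thus have $\psi_i=0$ for
$i>r$, no matter which representation $\phi$ is used.

\subsection{Passage to the limit}
Assume that the singular continuous parts of $\sigma=\wh{\vU}_{aa}$ and
$\sigma'=\wh{\vU}'_{a'a'}$ are not mutually singular. Apply
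Lemma~\ref{lem:scales} with a Lebesgue null set $A$ that carries
$\sigma_{\mathsf{sc}}$ and contains no atom of $\sigma$. We write $s.\Xi$ for
the image of a measure $\Xi$ under $t\mapsto st$.

\begin{lemma}\label{lem:limit}
  Let $n_j$ and $n'_j$ be integers such that $\lambda^{n_j}r_j$ and
  $\lambda'^{\,n'_j}/\lambda^{n_j}$ converge to positive limits, and call the
  second limit $s$. Then, there are characters $\chi$ of $\vG$ and $\chi'$
  of $\vG'$ and distributions with
  \begin{equation}\label{eq:relation}
     \psi_0+\sum_{i=1}^{r}\psi_i*\Xi_i^{\chi}
     +\sum_{i=1}^{r'}\psi'_i*s.\bigl(\Xi_i'^{\,\chi'}\bigr)=0
     \qquad\text{and}\qquad(\psi_1,\dots,\psi_r)\ne 0 .
  \end{equation}
  Their supports lie in $[-C(1+s),C(1+s)]$, where $C$ depends only on the
  rules and the choices above. If $\lambda=\lambda'$, $\vG=\vG'$ and
  $n_j=n'_j$, one can take $\chi=\chi'$.
\end{lemma}

\begin{proof}
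  Take the comb of the tiles of type $a$ in $\varrho^{n_j}\omega$, multiply
  it by $\ee^{-2\pi\ii c_jt}$, and shrink it by the factor
  $\lambda^{-n_j}$. The result is a simple decoration of $\omega$ with
  character $\chi_j(z)=\ee^{-2\pi\ii c_j\lambda^{n_j}z}$. So is its
  derivative. After multiplying by constants, their diffraction measures
  $\tau_{j,0}$ and $\tau_{j,1}$ are the images of $\sigma_{j,0}$ and
  $\sigma_{j,1}$ under dilation by $\lambda^{n_j}r_j$.

  By Lemmas~\ref{lem:scales}\,(1) and \ref{lem:compact}, we may pass to a
  subsequence along which $\chi_j\to\chi$ and the Fourier transforms of all
  representing distributions converge locally uniformly. Then, $\tau_{j,i}$
  converges vaguely to the diffraction $\tau_i$ of a decoration with
  character $\chi$. The Fourier transforms of the coefficients in
  Eq.~\eqref{eq:expand} converge locally uniformly as well, so the limit
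  coefficients still vanish beyond the index $r$.

  Suppose that the limit coefficients $\psi_1,\dots,\psi_r$ vanish for
  $\tau_i$. Take the Fourier transform of Eq.~\eqref{eq:expand} for
  $\tau_{j,i}$, and restrict it to the rescaled copy of $A$. The term with
  $\Xi_0=\delta_0$ is absolutely continuous and drops out, while the others
  tend to $0$ in total variation on compact sets. Outside the copy of $A$,
  the mass of $\tau_{j,i}$ on compact sets tends to $0$ by
  Lemma~\ref{lem:scales}\,(1). So, $\wh{P^{\chi}}\,\tau_i=0$. By
  Lemma~\ref{lem:scales}\,(2), the supports of $\tau_0$ and $\tau_1$ together
  contain two distinct points. In view of Lemma~\ref{lem:atoms}, there is
  thus an $i\in\{0,1\}$ with $(\psi_1,\dots,\psi_r)\ne 0$.

  For this $i$, repeat the construction with $\varrho'$, $\sigma'$ and $n'_j$.
  This is possible because $\sigma'\leqslant h\sigma+\eta$. Since
  $\eta_{j,i}\to 0$, the two limit autocorrelations $\gamma$ and $\gamma'$
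  satisfy $\gamma=c\cdot s.\gamma'$ with $c>0$. Now, convolve this identity
  with $P^{\chi}*s.(P'^{\,\chi'})$ and insert Eq.~\eqref{eq:expand} on both
  sides. Compactly supported distributions have no zero divisors, so we
  obtain Eq.~\eqref{eq:relation}. The last claim is clear from the formula
  for $\chi_j$.
\end{proof}

\begin{prop}\label{prop:linked}
  Assume that the singular continuous parts of $\sum_a\wh{\vU}_{aa}$ and
  $\sum_a\wh{\vU}'_{aa}$ are not mutually singular. Then, suitable powers of
  $\varrho$ and $\varrho'$ have the same multiplier, one has $L=L'$, and these
  powers are linked.
\end{prop}

\begin{proof}
  Let $G=\vG\oplus\vG'$. View the $\Xi_i$ and the $\Xi'_i$ as functions on
  $G$ that live on the first and the second summand, respectively. Together
  with $\delta_0$, they are independent over $\CC[G]$. Indeed, in a relation
  \[
     Q_0+\sum_{i\geqslant 1}Q_i*\Xi_i+\sum_{i\geqslant 1}Q'_i*\Xi'_i=0,
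  \]
  the first sum lives on finitely many cosets of $\vG$, and the second on
  finitely many cosets of $\vG'$. Both thus have finite support. Restricting
  to each of these cosets gives $Q_i=0$ and $Q'_i=0$ for $i\geqslant 1$, and
  then $Q_0=0$.

  Let $\cS$ be the set of $s\in[1,\lambda']$ for which a relation
  \eqref{eq:relation} holds with the stated bound on the supports. If $\cS$
  contained a convergent sequence of distinct numbers $s_j$, then
  Lemma~\ref{lem:indep}, applied with $\pi_j(z,z')=z+s_jz'$, would give a
  contradiction. So, $\cS$ is finite. The same lemma, for a constant
  sequence, shows that $\vG\cap s\vG'\ne\{0\}$ for all $s\in\cS$.

  Along a subsequence, we can choose $n_j$ and $n'_j$ as in
  Lemma~\ref{lem:limit}, with a limit $s_0\in[1,\lambda']$. Shifting them by
  fixed integers shows that $\cS$ contains all numbers
  $s_0\lambda^{p}\lambda'^{\,p'}$, with $p,p'\in\ZZ$, that lie in
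  $[1,\lambda']$. So, $\log\lambda'/\log\lambda$ is rational.

  Pass to powers with $\lambda=\lambda'$, and take $n'_j=n_j$. Then,
  $1\in\cS$, which gives $L\cap L'\ne\{0\}$ and hence $L=L'$. We may now start
  again with $\vG=\vG'$, and obtain Eq.~\eqref{eq:relation} with $s=1$ and
  $\chi=\chi'$. By Lemma~\ref{lem:indep} for $G=\vG$, the family
  $\delta_0,\Xi_1,\dots,\Xi_r,\Xi'_1,\dots,\Xi'_{r'}$ is dependent over
  $\CC[\vG]$. The images of $\Xi_1,\dots,\Xi_r$ in $\cD$ are independent, as are
  those of $\Xi'_1,\dots,\Xi'_{r'}$. Their spans thus intersect non-trivially.
\end{proof}

\section{Invariant subspaces of the cocycle}\label{sec:algebra}

In this section and the next, $\varrho$ and $\varrho'$ are non-degenerate and
have the same $\lambda$ and $L$. After a common change of scale, we may
assume $L=\QQ(\lambda)$. We shall see that the behaviour of the cocycle at
the origin forces it to be highly irreducible.

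\subsection{Coordinates at the origin}
Let $z^{(1)}=z,z^{(2)},\dots,z^{(d)}$ be the conjugates of $z\in L$, ordered so
that $\lambda^{(j)}=\theta_j$. We identify $\delta_z$ with the function
$x\mapsto\exp\bigl(\sum_jx_jz^{(j)}\bigr)$ on $\CC^d$. Then,
$(\alpha f)(x)=f(\theta x)$ with $\theta=\diag(\theta_1,\dots,\theta_d)$.
Exponentials with distinct frequencies are linearly independent, so a
non-zero element of $R$ vanishes identically on none of the $d$ coordinate
axes.

On chains, we make the constant change of basis
$e_a\mapsto(\ell_a^{(j)})^{}_{j}$, and call the new standard basis
$\varepsilon_1,\dots,\varepsilon_d$. With
$\langle x,\xi\rangle=\sum_jx_j\xi_j$, we get
\begin{equation}\label{eq:origin}
   (\varrho\xi)(x)=B(x)\,\xi(\theta x),\qquad B(0)=\theta,\qquad
   (\partial\xi)(x)=\bigl\langle x+O(|x|^2),\xi(x)\bigr\rangle .
\end{equation}
Up to the sign of $\partial$, the same formulas hold for $\wt{\varrho}$,
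$\varrho'$ and $\wt{\varrho}{\,}'$.

Restriction to the axis $x=k\varepsilon_1$ embeds $K$ into the field
$\wh{K}=\CC(\!(k)\!)$ of formal Laurent series, on which $\alpha$ acts by
$k\mapsto\lambda k$. By Eq.~\eqref{eq:origin}, the power series in
$\wh{K}\otimes_KV$ form a free module whose values at $k=0$ fill the space
$V_0=\langle\varepsilon_2,\dots,\varepsilon_d\rangle$. If $I$ and $J$ are
multi-indices of equal length in $\theta_2,\dots,\theta_d$, condition (N1)
gives
\begin{equation}\label{eq:nonres}
   \lambda^n\theta^I=\theta^J\quad\Longrightarrow\quad n=0 .
\end{equation}
Solving order by order, we thus find unique power series $\Phi_2,\dots,\Phi_d$
in $\wh{K}\otimes_KV$ with $\Phi_i(0)=\varepsilon_i$ and
$\varrho\Phi_i=\theta_i\Phi_i$. We call this basis the \emph{frame} of $V$. It
identifies $\wh{K}\otimes_KV$ with $\wh{K}\otimes_{\CC}V_0$, and does not change
when we pass to a power of $\varrho$. The spaces $\wt{V}$, $V'$ and $\wt{V}'$
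have frames as well, with the same $V_0$.

\subsection{Tensor products}
Let $E$ be a finite direct sum of tensor products over $K$, each with the same
number $m$ of factors from $\{V,\wt{V},V',\wt{V}'\}$. The inflations act on $E$
by a semilinear bijection, which we again call $\varrho$. The frames identify
$\wh{K}\otimes_KE$ with $\wh{K}\otimes_{\CC}E_0$, where $E_0$ is a direct sum of
copies of $V_0^{\otimes m}$. The group $\mathrm{SL}(V_0)$ acts on $E_0$ through
all tensor factors at once.

\begin{prop}\label{prop:fibre}
  Let $N\subseteq E$ be a $\varrho$-invariant $K$-subspace. Then,
  $\wh{K}\otimes_KN=\wh{K}\otimes_{\CC}N_0$ for a subspace $N_0\subseteq E_0$ that
  is invariant under $\mathrm{SL}(V_0)$.
\end{prop}

\begin{proof}
  Take the reduced echelon basis of $\wh{K}\otimes_KN$ with respect to the
  frames. By its uniqueness, each basis vector is mapped by $\varrho$ to a
  constant multiple of itself. Its entries $f$ thus satisfy equations of the
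  form $\theta^If(\lambda k)=\theta^Jf(k)$, and are constant by
  Eq.~\eqref{eq:nonres}. This gives $N_0$.

  Let $r=\dim N>0$ and $\mu=rm$. View the line $\bigwedge^rN$ inside a direct sum
  of copies of $(K^d)^{\otimes\mu}$. For a suitable lattice, it has a generator
  $c$ whose coordinates are Laurent polynomials without common factor. Then,
  $\varrho c=pc$ with a Laurent polynomial $p$. We have $p(0)\ne 0$. Otherwise,
  since the matrices $B$ are invertible near $0$, the function $c(\theta x)$ would
  vanish along a hypersurface through $0$, which coprimality forbids.

  Let $c_n$ be the lowest non-zero homogeneous term in the Taylor series of $c$,
  of degree $n$. By Eq.~\eqref{eq:origin}, the components of $c_n(x)$ lie in
  $(x^{\perp})^{\otimes\mu}$, where $x^{\perp}=\{\xi:\langle x,\xi\rangle=0\}$.
  They are thus sections of $\Omega(1)^{\otimes\mu}\otimes\mathcal{O}(n)$ on
  $\mathbb{P}^{d-1}$, with $\Omega$ the cotangent bundle. The tensor power
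  $\Omega(1)^{\otimes\mu}$ is a sum of Schur functors $S_\kappa(\Omega(1))$, for
  partitions $\kappa$ of $\mu$ with at most $d-1$ parts. By the Borel--Weil theorem
  \cite{Bott}, the bundle $S_\kappa(\Omega(1))\otimes\mathcal{O}(n)$ has a non-zero
  section if and only if $n\geqslant\kappa_1$. Consequently,
  \begin{equation}\label{eq:slope}
      \mu\leqslant(d-1)\,n .
  \end{equation}
  In the case of equality, only $\kappa=(n,\dots,n)$ contributes, and each $c_n(x)$
  is invariant under $\mathrm{SL}(x^{\perp})$.

  We obtain the opposite inequality from the axes. Comparing the coefficients of
  one monomial of $c_n$ in $\varrho c=pc$ gives $p(0)=\theta^{v}$, for a vector
  $v\in\ZZ^d$ with coordinate sum $n+\mu$. On the $j$th axis, $c$ vanishes to a
  finite order $n_j\geqslant n$, and its leading coefficient has components in
  $(\varepsilon_j^{\perp})^{\otimes\mu}$. This gives $p(0)=\theta^{v(j)}$, where
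  $v(j)$ has coordinate sum $n_j+\mu$ and $j$th coordinate $n_j$. By (N1), we have
  $v(j)=v+t_j(1,\dots,1)$ with $t_j\in\ZZ$. Hence,
  \[
      n_j=n+d\,t_j\qquad\text{and}\qquad n_j=v_j+t_j .
  \]
  The first identity shows $t_j\geqslant 0$. Summing both over $j$ yields
  \[
      \mu-(d-1)\,n=(d-1)\sum_{j}t_j\geqslant 0 .
  \]
  So, equality holds in Eq.~\eqref{eq:slope}, and all $t_j$ vanish. In particular,
  $c_n(\varepsilon_1)$ is the leading coefficient of $c$ on the first axis, and thus
  spans $\bigwedge^rN_0$. It is invariant under $\mathrm{SL}(V_0)$, and hence so is
  $N_0$.
\end{proof}

\begin{coro}\label{coro:schur}
  The following properties hold, also for the powers of the rules.
  \begin{enumerate}\itemsep=2pt
  \item The only $\varrho$-invariant subspaces of $V$ are $0$ and $V$.
  \item A $K$-linear map $C\colon V\to V'$ with $\varrho'C=C\varrho$ is a complex
    scalar with respect to the frames. Any two such maps are thus linearly
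    dependent over $\CC$.
  \item An $R$-linear form on $R^d$ that annihilates all tilings vanishes on $V$.
  \end{enumerate}
\end{coro}

\begin{proof}
  For (1), apply Proposition~\ref{prop:fibre} with $E=V$. For (2), apply it to the
  graph of $C$ in $V\oplus V'$, and use Schur's lemma.

  For (3), let $U\subseteq K^d$ be the common kernel of all such forms. One of them
  is $\partial$, so $U\subseteq V$. If $\varphi$ is such a form, then so is
  $\alpha^{-1}\varphi\varrho$, whence $U$ is invariant. If $U=0$, some $0\ne P\in R$
  satisfies $P*\omega_a=0$ for all $a$. This recursion determines a tiling from any
  sufficiently long patch, in contradiction to aperiodicity. So, $U=V$ by (1).
\end{proof}

\section{Reconstruction of the tiling}\label{sec:recon}

Assume now that there is a $K$-linear isomorphism $C\colon V\to V'$ with
\begin{equation}\label{eq:proj}
   \varrho'\,C=u\,C\varrho\qquad\text{for some }u\in K^{\times}.
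\end{equation}
We shall show that $\YY$ and $\YY'$ are MLD. By
Fact~\ref{fact:koszul}, a semilinear map on $V$ that sends the vectors
$q_ae_b-q_be_a$ to finite chains extends to all chains. Its action on cycles does
not depend on the extension, and identities between such maps that hold on $V$ also
hold for infinite cycles. We call such a map \emph{polynomial}.

\subsection{Removal of the scalar and of the poles}
The following step is the only one that uses (N2).

\begin{lemma}\label{lem:poles}
  After multiplying $C$ by an element of $K^{\times}$, Eq.~\eqref{eq:proj} holds with
  a constant $u=c\in\CC^{\times}$, and $c^{d-1}$ is an integer power of $\lambda$. For
  large $n$, the maps $S=C\varrho^n$ and $S'=C^{-1}\varrho'^{\,n}$ are then polynomial.
\end{lemma}

\begin{proof}
  Choose a lattice over which $C$ and $u$ are defined. Outside a finite subset of the
  torus $X$, the spaces $V$ and $V'$ define subbundles of the trivial bundle. So, a
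  linear map between such spaces has an order of vanishing along each prime divisor
  $D$. The restriction of $B^{(n)}$ to cycles has order $0$, because $B^{(n)}$ would
  otherwise have rank at most $1$ along $D$. The same holds for $B'^{(n)}$.

  Let $\cE$ be the finite set of prime divisors along which $C$ is not a bundle
  isomorphism. Iterating Eq.~\eqref{eq:proj} gives
  \begin{equation}\label{eq:iter}
     B'^{(n)}\cdot\alpha^nC=\bigl(u\cdot\alpha u\cdots\alpha^{n-1}u\bigr)\,C\,B^{(n)}
  \end{equation}
  on cycles. By Lemma~\ref{lem:divisor}, the sum
  $s(D)=\sum_{j\geqslant 0}\ord_{\alpha^jD}(u)$ is finite, and $\alpha^nD\notin\cE$ for
  large $n$. Comparing orders in Eq.~\eqref{eq:iter} shows that $s(D)=0$ for
  $D\notin\cE$. Hence, $s$ is the divisor of a rational function $f$. Since
  $\ord_D(u)=s(D)-s(\alpha D)$, we have $u=c\,\delta_t\,f/\alpha f$ with
  $c\in\CC^{\times}$ and $t\in L$. Multiplying $C$ by $f\,\delta_{t/(1-\lambda)}$ replaces
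  $u$ by $c$. The determinant $g\in\wh{K}$ of $C$ with respect to the frames then satisfies
  $g(\lambda k)=c^{d-1}g(k)$, so $c^{d-1}\in\lambda^{\ZZ}$.

  Enlarge the lattice and redefine $\cE$ for the new $C$. The right-hand side of
  Eq.~\eqref{eq:iter} can have a pole along $D$ only if $D\in\cE$, and the left-hand side
  only if $\alpha^nD\in\cE$. For large $n$, no divisor has both properties. Then, $CB^{(n)}$
  has no poles, and $S$ is polynomial. The argument for $S'$ is the same.
\end{proof}

For a tiling $\omega$, the chain $S\omega$ is a cycle that consists of weighted tiles of
$\varrho'$. It is locally derived from the expanded tiling $\lambda^n\omega$, and satisfies
\begin{equation}\label{eq:shift}
    \varrho'S\omega=c\,S\varrho\,\omega\qquad\text{and}\qquad
    S'S\omega=c^n\varrho^{2n}\omega .
\end{equation}
In particular, $S\omega\ne 0$. A priori, its tiles may overlap and carry complex weights. We
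have to exclude both possibilities.

\subsection{From weighted tiles to tilings}
For a chain $\xi$, let $J_\xi(t)$ be the number of tiles with non-zero weight that contain
$t$, and $m_\xi(t)$ the sum of the moduli of their weights. Each tile that contains $t$ has
exactly one subtile that contains $\lambda t$. Therefore,
\begin{equation}\label{eq:mono}
    J_{\varrho'\xi}(\lambda t)\leqslant J_\xi(t)\qquad\text{and}\qquad
    m_{\varrho'\xi}(\lambda t)\leqslant m_\xi(t).
\end{equation}
The mean of $m_{S\omega}$ is positive and independent of $\omega$. So, Eqs.~\eqref{eq:shift}
and \eqref{eq:mono} give $|c|\leqslant 1$. The same argument for $S'$ gives $|c|\geqslant 1$.
By Lemma~\ref{lem:poles}, $c$ is then a root of unity. After passing to a power of both rules,
we may assume $c=1$.

\begin{lemma}\label{lem:weights}
  The function $J_{S\omega}$ is a constant $J\geqslant 1$ that does not depend on $\omega$, and
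  all non-zero weights of the chains $S\omega$ are equal.
\end{lemma}

\begin{proof}
  The step function $J_{S\omega}(t)-J_{S\varrho\omega}(\lambda t)$ is non-negative, locally derived
  from $\lambda^n\omega$, and of mean $0$. It thus vanishes. A value that $J_{S\omega}$ takes on an
  interval is then taken by $J_{S\varrho^m\omega}$ on an interval that is $\lambda^m$ times as long.
  By repetitivity, $J_{S\omega}$ is a constant $J$. Moreover, no two tiles of $S\omega$ have a common
  subtile, so that weights are inherited under $\varrho'$.

  Fix a non-zero weight that occurs, and let $Y\omega$ be the sum of the tiles of $S\omega$ with this
  weight, each now taken with weight $1$. Then, $Y\omega$ is locally derived from $\lambda^n\omega$,
  and $\varrho'Y=Y\varrho$ on tilings. Since $\partial'Y\varrho^m\omega=\alpha^m\partial'Y\omega$, the
  support of $\partial'Y\omega$ has density $0$, and is thus empty. So, $Y\omega$ is a cycle.

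  We claim that $Y\varrho^m$ is given by a polynomial map when $m$ is large. There is a $\rho>0$,
  independent of $m$, with the following property. At distance more than $\rho$ from the vertices of
  $\lambda^{n+m}\omega$, the chain $Y\varrho^m\omega$ depends only on the surrounding tile of
  $\lambda^{n+m}\omega$. Fix a small $\epsilon>0$. For a legal word $aa'$ and large $m$, let $Y_m(aa')$
  be the part of $Y\varrho^m\omega$ with left endpoints in $[-\epsilon\lambda^m,\epsilon\lambda^m]$,
  where $\omega$ has a vertex of type $aa'$ at $0$. This part depends only on $aa'$.

  Let $(\gamma_{aa'})$ be an array on the legal words whose row and column sums all vanish, and put
  $\xi_m=\sum\gamma_{aa'}Y_m(aa')$. All contributions outside $[-\rho,\rho]$ cancel. So, the $\xi_m$ are
  finite cycles that take only finitely many values, and $\varrho'\xi_m=\xi_{m+1}$ for large $m$. Some
  $\xi_m$ is thus fixed by a power of $\varrho'$. As $\dim V'\geqslant 2$,
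  Corollary~\ref{coro:schur}\,(1) forces it to vanish, together with all later ones. Applying this to a
  basis of the arrays, we see for large $m$ that $Y_m(aa')=f(a)+g(a')$, with finite chains $f(a)$ and
  $g(a')$. Hence, $Y\varrho^m\omega$ is a sum over the tiles of $\lambda^{n+m}\omega$ of translates of
  finite chains that depend only on the tile type. This proves the claim.

  By Corollary~\ref{coro:schur}\,(3), this polynomial map sends $V$ to $V'$ and intertwines $\varrho$
  with $\varrho'$. By Corollary~\ref{coro:schur}\,(2), it is a constant multiple of
  $C\varrho^{n+m}=S\varrho^m$. So, $S\varrho^m\omega$ has only one non-zero weight, and the same then holds
  for all $S\omega$ by minimality.
\end{proof}

\begin{prop}\label{prop:MLD}
  If Eq.~\eqref{eq:proj} has a solution, $\YY$ and $\YY'$ are MLD. Moreover, a $K^{\times}$-multiple of $C$
  intertwines suitable powers of the rules and satisfies $(\wt{C}\otimes C)\,\vU=\kappa\,\vU'$ over $\cD$,
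  for some $\kappa>0$.
\end{prop}

\begin{proof}
  Multiply $C$ by a constant so that the weight in Lemma~\ref{lem:weights} is $1$. The lemma also applies
  to $S'$, with a multiplicity $J'$ and a single weight $\zeta$.

  Over a short interval without vertices, $S\omega$ consists of $J$ tiles. Over an interval that is
  $\lambda^m$ times as long, $S\varrho^m\omega=\varrho'^{\,m}S\omega$ thus agrees with a sum of $J$ tilings
  $\omega'_1,\dots,\omega'_J$ from $\YY'$. For large $m$, Eq.~\eqref{eq:shift} shows that
  $\sum_iS'\omega'_i$ agrees with the tiling $\varrho^{2n+m}\omega$ over some interval. All weights of the
  $S'\omega'_i$ equal $\zeta$, so nothing cancels, and $J'=1$. By symmetry, $J=1$.

  Consequently, $S\omega$ covers each point by exactly one tile, of weight $1$. We have just seen that
  arbitrarily long patches of this kind are legal, so $S\omega\in\YY'$ by repetitivity. Now, $S\omega$ is
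  locally derived from $\lambda^n\omega$, while $\lambda^{-n}\varrho^{2n}\omega$ is locally derived from
  $S\omega$ by Eq.~\eqref{eq:shift}. By recognisability, both $\lambda^n\omega$ and
  $\lambda^{-n}\varrho^{2n}\omega$ are MLD with $\varrho^n\omega\in\YY$. So, the hulls are MLD.

  Finally, the pair correlations of $S\omega$ are given by $\vU'$, and also by a positive multiple of
  $(\wt{S}\otimes S)\,\vU$. Over $\cD$, the latter equals $\lambda^n(\wt{C}\otimes C)\,\vU$ by
  Eq.~\eqref{eq:reno}.
\end{proof}

\section{Kronecker products and spectral rigidity}\label{sec:kron}

\subsection{Undoing the Kronecker product}
It remains to pass from an identity between pair correlations, which live in $\wt{V}\otimes V$, to an
equivalence between the factors. This is where the reflection enters.

\begin{theorem}\label{thm:linked}
  If two non-degenerate rules are linked, $\YY'$ is MLD with $\YY$ or with $-\YY$.
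\end{theorem}

\begin{proof}
  Let $E=(\wt{V}\otimes V)\oplus(\wt{V}'\otimes V')$, and let $\cN\subseteq E$ be the smallest $K$-subspace
  with $(\vU,\vU')\in\cN\otimes_K\cD$. It is invariant by Eq.~\eqref{eq:reno}. Its dimension is that of the
  joint span of all $\vU_{ab}$ and $\vU'_{ab}$ in $\cD$, while its two projections have the dimensions of the
  separate spans. As the rules are linked, $\cN$ is not the direct sum of its projections.

  The symmetric and the alternating square of $V_0$ are non-isomorphic irreducible modules for
  $\mathrm{SL}(V_0)$. Proposition~\ref{prop:fibre} thus gives
  \[
      \cN_0=\bigl(S^2V_0\otimes A_+\bigr)\oplus\bigl({\textstyle\bigwedge^2}V_0\otimes A_-\bigr)
  \]
  with subspaces $A_\pm\subseteq\CC^2$, where the two coordinates refer to the two summands of $E$. At least
  one of $A_\pm$ is \emph{oblique}, by which we mean a line other than a coordinate axis.

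  Let $\mathfrak{g}$ be the stabiliser of $\cN$ in the Lie algebra
  $\mathfrak{sl}(\wt{V})\oplus\mathfrak{sl}(V)\oplus\mathfrak{sl}(\wt{V}')\oplus\mathfrak{sl}(V')$ over $K$. It
  is invariant under conjugation by the inflations. With respect to the frames, $\wh{K}\otimes_K\mathfrak{g}$ is
  spanned by the stabiliser $\mathfrak{g}_0$ of $\cN_0$ in $\mathfrak{sl}(V_0)\otimes\CC^4$. Since
  $\mathfrak{g}_0$ contains the diagonal copy of the simple algebra $\mathfrak{sl}(V_0)$, it equals
  $\mathfrak{sl}(V_0)\otimes A$ for a unital subalgebra $A$ of $\CC^4$. Hence, $A$ consists of the functions that
  are constant on the blocks of some partition of the four spaces $\wt{V},V,\wt{V}',V'$.

  Suppose that two of these spaces, $W$ and $W'$, lie in one block. The projection of $\mathfrak{g}$ to the
  corresponding summands is then the graph of a $K$-linear map, which is the identity with respect to the frames.
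  It thus extends to an algebra isomorphism $\End(W)\to\End(W')$, which is conjugation by some
  $C\colon W\to W'$. The invariance of $\mathfrak{g}$ means that $C$ intertwines the two inflations up to a scalar,
  as in Eq.~\eqref{eq:proj}. By Proposition~\ref{prop:MLD}, the two corresponding hulls are MLD. So, we are done if
  some block contains both a primed and an unprimed space.

  Assume that no block does. Then, $(Z,Z,0,0)\in\mathfrak{g}_0$ for all $Z\in\mathfrak{sl}(V_0)$. This is
  incompatible with an oblique $A_\pm$, unless $\mathfrak{sl}(V_0)$ acts trivially on the corresponding square. We
  are left with the case that $d=3$ and $A_-$ is oblique.

  If $\wt{V}$ and $V$ were in different blocks, $\cN_0$ would be invariant under all $(Z,0,0,0)$ and $(0,Z,0,0)$.
  These elements act irreducibly on the first summand $V_0\otimes V_0$ of $E_0$ and trivially on the second. Since
  $\cN_0$ has a non-zero projection to the first summand, it would contain this summand, and $A_-$ would not be
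  oblique. So, $\wt{V}$ and $V$ lie in one block.

  Proposition~\ref{prop:MLD} now provides an intertwiner $C\colon V\to\wt{V}$ of suitable powers that maps $\vU$ to
  a positive multiple of the pair correlations of $-\YY$. The latter are obtained from $\vU$ by exchanging the two
  indices. With $\mathsf{f}$ denoting the flip of the tensor factors, we thus have
  \[
      \bigl(\wt{C}\otimes C-\kappa\,\mathsf{f}\,\bigr)\,\vU=0\qquad\text{with }\kappa>0 .
  \]
  By Corollary~\ref{coro:schur}\,(2), $C$ is a scalar $c$ with respect to the frames. Evaluating at $k=0$ shows that
  $\wt{C}$ is the scalar $\bar{c}$. So, the first projection of $\cN_0$ lies in the kernel of
  $|c|^2-\kappa\,\mathsf{f}$, and hence in $S^2V_0$. This contradicts the obliqueness of $A_-$.
\end{proof}

\subsection{Conclusions}
We can now state our main result.

\begin{theorem}\label{thm:main}
  Let $\varrho$ and $\varrho'$ be non-degenerate inflation rules, each on at least three letters, with hulls $\YY$ and
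  $\YY'$. Assume that the multiplier of $\varrho$ is not a PV number. Then, the following properties are equivalent.
  \begin{enumerate}\itemsep=2pt
  \item For some choice of weights, the singular continuous parts of the diffraction measures of $\YY$ and $\YY'$ are
    not mutually singular.
  \item The Koopman representations of $(\YY,\RR)$ and $(\YY',\RR)$ are unitarily equivalent.
  \item The flow $(\YY',\RR)$ is measure-theoretically isomorphic to $(\YY,\RR)$ or to its time reversal.
  \item The hull $\YY'$ is MLD with $\YY$ or with $-\YY$.
  \end{enumerate}
  If they fail, the singular continuous parts of the maximal spectral types of the two flows are mutually singular.
\end{theorem}

\begin{proof}
  Every diffraction measure of a weighted Dirac comb on $\YY$ is absolutely continuous with respect to
  $\sum_a\wh{\vU}_{aa}$. So, (1) implies (4) by Proposition~\ref{prop:linked} and Theorem~\ref{thm:linked}.

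  A mutual local derivation is a topological conjugacy, and both flows are uniquely ergodic. So, (4) implies (3). A
  Koopman representation commutes with complex conjugation, whence its spectral type and multiplicity function are
  symmetric under $k\mapsto-k$. So, (3) implies (2). Finally, Fact~\ref{fact:type} shows that (2) implies (1), and also
  gives the last claim.
\end{proof}

\section{Applications and outlook}\label{sec:appl}

\subsection{Two rules with the same matrix}
Consider the ternary relatives of the rule from \cite{BFGR} given by
\[
   \varrho\colon\ 0\mapsto 1,\ \ 1\mapsto 2,\ \ 2\mapsto 0111
   \qquad\text{and}\qquad
   \varrho'\colon\ 0\mapsto 1,\ \ 1\mapsto 2,\ \ 2\mapsto 1011 .
\]
They share a primitive substitution matrix with the irreducible characteristic polynomial $x^3-3x-1$, whose roots are
approximately $1.879$, $-1.532$ and $-0.347$. Both rules are invertible, hence non-degenerate by
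Fact~\ref{fact:criteria}, and $\lambda$ is not a PV number. With the same tile lengths, the two hulls have the same
multiplier, density and tile frequencies.

Let a rule act on its legal two-letter words by sending $ab$ to the last letter of the image of $a$, followed by the first
letter of the image of $b$. For $\varrho$, the periodic words of this map are $10$, $11$, $12$, $20$, $21$ and $22$. For
$\varrho'$, they are $11$, $12$, $21$ and $22$. As bipartite graphs, both sets are connected, with two independent cycles and
one, respectively. By \cite{BD}, the first \v{C}ech cohomology groups of the hulls thus have ranks $5$ and $4$. So, the hulls
are not homeomorphic. By Theorem~\ref{thm:main}, their singular continuous spectra, which are non-zero, are mutually singular.

\subsection{Pisot multipliers}
Theorem~\ref{thm:linked} does not require a non-PV multiplier. It thus also restricts homometry in the pure point case, where
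the dynamical spectrum alone does not determine the MLD class.

\begin{coro}\label{coro:pisot}
  Let $\varrho$ and $\varrho'$ be non-degenerate rules with the same multiplier. Assume that two non-zero weighted Dirac combs on
  their hulls have the same diffraction measure, and that this measure is singular. Then, $\YY'$ is MLD with $\YY$ or with $-\YY$.
\end{coro}

\begin{proof}
  The common autocorrelation $\gamma$ is non-zero and has a singular transform, so it is not concentrated at $0$. This gives
  $L\cap L'\ne\{0\}$, hence $L=L'$. Suppose that $P*\gamma$ has finite support for some $0\ne P\in R$. Its transform is then both
  singular and absolutely continuous, so $\wh{P}\,\wh{\gamma}=0$. If $(u_a)$ are the weights, the locally derived comb
  $P*\sum_au_a\omega_a$ has zero diffraction, and thus vanishes. By Corollary~\ref{coro:schur}\,(3), we get $u_aq_b=u_bq_a$ for all
  $a,b$, and hence $u=0$. This contradiction shows that $\gamma\ne 0$ in $\cD$. So, the rules are linked.
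\end{proof}

\subsection{Outlook}
Several cases are not covered. On two letters, and thus for the rule of \cite{BFGR} itself, the space $V$ is one-dimensional.
The Kronecker product then retains only the modulus of a scalar cocycle, and the extension property in Fact~\ref{fact:koszul} fails.
Condition (N1) excludes reciprocal polynomials, and with them the rules that come from pseudo-Anosov maps. There, one would need a
symplectic version of Proposition~\ref{prop:fibre}. We do not know whether (N2) can be dropped. Finally, we have used natural tile
lengths throughout, and make no claim about the symbolic shift or about tilings in higher dimensions.

\section{Appendix A: Convolution equations for locally finite combs}

Here, we prove Lemma~\ref{lem:indep}. The \emph{width} of a finitely supported function on $G$ is the maximum of $|\pi|$ on its
support. By assumption, the support of each $\Xi_i$ meets each set $\{|\pi|\leqslant T\}$ in finitely many points. The first step is
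modelled on Kronecker's criterion for the rationality of a power series.

\begin{lemma}\label{lem:pade}
  For each $C'>0$, there is a $T>0$ with the following property. If $Q\in\CC[G]^q$ has width at most $C'$ and $\sum_iQ_i*\Xi_i$
  vanishes on $\{|\pi|\leqslant T\}$, then $Q=0$.
\end{lemma}

\begin{proof}
  Let $W_T$ be the span of all such $Q$ over the field of fractions of $\CC[G]$. These spaces decrease with $T$. If the claim fails,
  they equal some $W\ne 0$ for all $T\geqslant T_0$. Fix a vector $Q\ne 0$ as above for $T_0$, and put $\Theta=\sum_iQ_i*\Xi_i$. For
  $T\geqslant T_0$, express $Q$ in a basis of $W$ that consists of such vectors for $T$. With $D=qC'$, Cramer's rule gives a
  $0\ne P_T\in\CC[G]$ of width at most $D$ such that $P_T*\Theta$ vanishes on $\{|\pi|\leqslant T-D\}$.

  Fix $T>\max\{T_0,2D\}$, and write $P_T*\Theta=Z_++Z_-$, with $Z_\pm$ supported in $\{\pm\pi>D\}$. For $T'>T$, the function
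  \[
     P_{T'}*Z_++P_{T'}*Z_-=P_T*(P_{T'}*\Theta)
  \]
  vanishes on $\{|\pi|\leqslant T'-2D\}$. The two summands have disjoint supports, so each of them vanishes there. Suppose
  $Z_+\ne 0$, and let $h$ be the minimum of $\pi$ on its support. The parts of $Z_+$ and $P_{T'}$ on which $\pi$ is minimal are
  non-zero elements of the integral domain $\CC[G]$. So, $P_{T'}*Z_+$ is non-zero somewhere in $\{|\pi-h|\leqslant D\}$, which is
  impossible for large $T'$. Hence, $Z_+=0$, and likewise $Z_-=0$. Now, $P_T*\Theta=0$ contradicts the independence of the $\Xi_i$.
\end{proof}

The second step produces such a $Q$ from a distributional solution. It compares the volume of a box with that of its boundary, as in
the argument of Delyon and Souillard \cite{DS} for finite difference operators.

\begin{proof}[Proof of Lemma~\textnormal{\ref{lem:indep}}]
  Suppose that a solution $\psi=(\psi_i)\ne 0$ exists for infinitely many $j$. After smoothing, and increasing $C$ by $1$, we may assume
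  that $\psi$ is continuous. Let $\nu$ be the rank of $G$, and choose linear coordinates $g=(\pi(g),g^{\star})\in\RR\times\RR^{\nu-1}$ on
  $G\otimes\RR$. For a large fixed $b$, the box
  \[
     H=\{g\in G:|\pi(g)|\leqslant b,\ \|g^{\star}\|\leqslant\rho\}
  \]
  has at least $c\rho^{\nu-1}$ elements for all large $\rho$, with $c>0$. Put $C'=2C+b+2$, and take $T$ from Lemma~\ref{lem:pade}. Let
  $\Delta$ bound $\|z^{\star}\|$ for the finitely many $z$ in the supports of the $\Xi_i$ with $\inf_j|\pi_j(z)|\leqslant C'+T+1$. The shell
  \[
     H'=\{g\in G:|\pi(g)|\leqslant C',\ \rho<\|g^{\star}\|\leqslant\rho+2\Delta\}
  \]
  has $O(\rho^{\nu-2})$ elements, and is empty if $\nu=1$. Fix $\rho$ with $|H|>q\,|H'|$.

  Now, take a large $j$ for which a solution exists. Then, $\pi_j$ is injective on $H$. Moreover, for all $g$ with
  $\|g^{\star}\|\leqslant\rho+2\Delta$, we have $|\pi_j(g)|\leqslant|\pi(g)|+1$ if $|\pi(g)|\leqslant\max\{b,T\}$, and $|\pi(g)|\leqslant C'$
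  if $|\pi_j(g)|\leqslant C'-1$. Let $t_0$ be the left endpoint of the support of $\psi$. Choose $t>t_0$ with $\psi(t)\ne 0$ such that $t-t_0$
  is smaller than all gaps in $\pi_j(H)$. For $h\in H$, define a vector-valued function on $G$ by
  \[
      \Psi^h(g)=\overline{\chi(g)}\;\psi\bigl(t+\pi_j(g-h)\bigr).
  \]
  Evaluating the given relation at the points $t+\pi_j(g-h)$ shows that $\sum_i\Psi^h_i*\Xi_i=0$ on $G$, where all sums are finite. Each
  $\Psi^h$ is supported in $\{|\pi_j|\leqslant C'-1\}$.

  For $g,h\in H$, we have $\Psi^h(h)\ne 0$, and $\Psi^h(g)=0$ if $\pi_j(g)<\pi_j(h)$. The restrictions of the $\Psi^h$ to $H$ are thus linearly
  independent. Since $|H|>q\,|H'|$, some linear combination $\Psi$ of them vanishes on $H'$, but not on $H$. Let $Q$ be the restriction of $\Psi$
  to $\{\|g^{\star}\|\leqslant\rho\}$. It is non-zero, has width at most $C'$, and agrees with $\Psi$ on $\{\|g^{\star}\|\leqslant\rho+2\Delta\}$.

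  Let $|\pi(g)|\leqslant T$. In both $\sum_i(Q_i*\Xi_i)(g)$ and $\sum_i(\Psi_i*\Xi_i)(g)$, only values $\Xi_i(z)$ with $\|z^{\star}\|\leqslant\Delta$
  contribute. If $\|g^{\star}\|>\rho+\Delta$, all terms of the first sum vanish. Otherwise, it equals the second sum, which is $0$. This contradicts
  Lemma~\ref{lem:pade}.
\end{proof}

\section{Appendix B: The choice of scales}

\begin{proof}[Proof of Lemma~\textnormal{\ref{lem:scales}}]
  By the differentiation theorem for Radon measures \cite[Ch.~2]{Mat}, we can find a point $k_0\in A$ at which $h=(\mathrm{d}\sigma'/\mathrm{d}\sigma)(k_0)$
  is positive and finite, and where the intervals $I(\rho)=[k_0-\rho,k_0+\rho]$ satisfy
  \[
      \eta\bigl(I(\rho)\bigr)=o\bigl(\sigma(I(\rho))\bigr)\qquad\text{and}\qquad
      \sigma\bigl(I(\rho)\bigr)/\rho^2\to\infty\qquad\text{as }\rho\to 0 .
  \]
  By translation boundedness, $\sigma(I(\rho))/\rho^2$ and $\eta(I(\rho))/\rho^2$ are bounded when $\rho$ is bounded away from $0$. Choose
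  $\rho_j\geqslant 1/j$ at which the first quotient attains at least half of its supremum over $[1/j,\infty)$. Then, $\rho_j\to 0$. With $I_j=I(\rho_j)$ and
  $m_j=\sigma(I_j)$, there are positive numbers $\epsilon_j\to 0$ such that
  \[
     \sigma\bigl(I(\rho)\bigr)\leqslant 2\,m_j(\rho/\rho_j)^2\qquad\text{and}\qquad
     \eta\bigl(I(\rho)\bigr)\leqslant\epsilon_j\,m_j(\rho/\rho_j)^2
  \]
  for all $\rho\geqslant\rho_j$. Put $\mu=\sigma+\eta/\epsilon_j$ and $W(k)=\min\{1,\rho_j^4/|k-k_0|^4\}$. Summing over dyadic shells gives
  $\int W\dd\mu\leqslant Cm_j$. Here and below, $C$ denotes absolute constants.

  For large $j$, we have $\sigma(A\cap I_j)\geqslant\frac{9}{10}m_j$. As $\sigma|_A$ is continuous, there is a shortest interval
  $[c_j-r_*,c_j+r_*]\subseteq I_j$ of $\sigma|_A$-mass $\frac1{10}m_j$, and $r_*>0$. The set $I_j\cap[c_j-2r_*,c_j+2r_*]$ then has $\sigma|_A$-mass at most
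  $\frac2{10}m_j$. Let $r$ run through the numbers $2r_*,4r_*,\dots$ that do not exceed $2\rho_j$, write $y=(k-c_j)/r$, and put
  $a(r)=\sigma(\{1\leqslant|y|\leqslant 2\})$. Then,
  \[
      \sum_r a(r)\geqslant\tfrac{7}{10}\,m_j,\qquad
      w(y)\leqslant C\,W(k),\qquad\sum_r y^2w(y)\leqslant C\,W(k).
  \]
  Integrating the last inequality and comparing with the first, we find one of these radii, $r_j$ say, with $a(r_j)>0$ and
  \[
      \int y^2w(y)\dd\mu(k)\leqslant C\,a(r_j).
  \]
  With $m_{j,1}=a(r_j)$, this gives both claims for $i=1$. For $i=0$, take $m_{j,0}=\frac1{10}m_j$. Then, (1) follows from $w(y)\leqslant C\,W(k)$, and (2)
  from $r_j\geqslant 2r_*$.
\end{proof}

\end{document}
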